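\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title[Stable embeddings of CR three-manifolds]
{{\bf Localization of the relative index and stable embeddings of CR three-manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\C{\mathbb{C}}
\newcommand\Hei{\mathbb{H}}
\newcommand\cO{\mathcal{O}}
\newcommand\cH{\mathcal{H}}
\newcommand\cF{\mathcal{F}}
\newcommand\fm{\mathfrak{m}}
\newcommand\e{\varepsilon}
\newcommand\ol{\overline}
\newcommand\pa{\partial}
\newcommand\ind{\operatorname{ind}}
\newcommand\td{\operatorname{td}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Sing{\operatorname{Sing}}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\begin{abstract}
We prove that every compact embeddable strictly pseudoconvex CR three-manifold has a stable embedding: every nearby embeddable CR structure is induced by a nearby embedding. The proof localizes a characteristic number of the filling at finitely many points. It expresses the relative index of a small deformation as a sum of contributions from the singular points of the Stein filling, each bounded by the geometric genus. In particular, all embeddings are stable when the filling is smooth or has only rational singularities.
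\end{abstract}
\maketitle

\section{Introduction}

A compact strictly pseudoconvex CR manifold of dimension three need not embed in any $\C^N$, and embeddability can be destroyed by an arbitrarily small deformation; see \cite{BE1}. Even when the deformed structure is embeddable, it may have fewer CR functions than the original one.

Let $(M,J)$ be embeddable. A smooth CR function $u$ is called {\it stable} if, whenever embeddable CR structures $J_k$ converge to $J$ in $C^\infty$, there are smooth $J_k$-CR functions $u_k$ converging to $u$ in $C^\infty$. A CR embedding is {\it stable} if its components are. For hypersurfaces in $\C^2$, stability is known from the work of Lempert \cite{L1}, \cite{L2}. On the other hand, Catlin and Lempert \cite{CL} found unstable embeddings in higher codimension. This leads to the following problem, which goes back to Lempert (see \cite{L2}, \cite{E1}, \cite{EH}):
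\begin{quote}
{\it Does every embeddable CR three-manifold have a stable embedding?}
\end{quote}

There have been two main approaches. Epstein and Henkin \cite{EH} developed Lempert's method of attaching a pseudoconcave cap to $M$, and obtained stability results under cohomological hypotheses on the cap. Epstein \cite{E1} measured the loss of CR functions by a relative index $\ind(J,J')$, and in \cite{E2} he computed it from strictly pseudoconvex surfaces $X$, $X'$ bounded by the two structures:
\begin{equation}\label{index-intro}
\ind(J,J')=h^{0,1}(X)-h^{0,1}(X')+\td(X)-\td(X').
\end{equation}
Here $\td=(\chi+\sigma)/4$, where $\chi$ is the Euler characteristic and $\sigma$ is the signature. He deduced in \cite{E3} that the index is bounded above and that embeddability is a closed condition. The formula also gives stability when $h^{0,1}(X)=0$ and the intersection form of $X$ is negative definite. In general, however, it only counts the functions that are lost. Which functions are lost depends on the deformation, and the count does not show that the remaining ones separate the points of $M$.

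We determine the lost functions by localizing \eqref{index-intro}. The argument resembles Marugame's proof \cite{Ma} of the renormalized Gauss-Bonnet formula $\int_Xc_{n+1}(\Theta)=\chi(X)+\mu(M)$ of Burns and Epstein \cite{BE2}, which in turn follows Chern \cite{Ch}. In that proof, a vector field given at the boundary is extended inside with finitely many zeros. Off small balls around the zeros the Chern form has a global transgression, so the characteristic number splits into a boundary term and a sum of local indices. We work with the Todd number $\td$, and with two fillings at once. The analogue of the vector field is a holomorphic map whose components survive the deformation and which degenerates at finitely many points. The boundary terms of the two fillings agree, and only local indices are left. Since the numbers involved are homotopy invariants, the transgression can be done in cohomology, and the curvature formulas of \cite{Ma} are not needed.

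To state the result, let $\Omega$ be the normal Stein surface bounded by $(M,J)$ and $R$ the algebra of smooth CR functions, which we extend holomorphically to $\Omega$. For $x\in\Omega$, let $(\cO_x,\fm_x)$ be the local ring and $p_g(x)$ the geometric genus. For a compact oriented 4-manifold $Z$, we put $\beta(Z)=b^0(Z)+b^+(Z)$, the sum of the nullity and the positive index of its intersection form. The {\it limit algebra} of a sequence $J_k\to J$ is
\[
A=\{u\in R\ |\ u\text{ is the $C^\infty$ limit of smooth $J_k$-CR functions }u_k\}.
\]
By Gray's theorem, we may and do assume that the $J_k$ have the same contact distribution as $J$.

\begin{mainthm}\label{thm1}
Let $J_k$ be embeddable CR structures converging in $C^\infty$ to an embeddable structure $J$. After passing to a subsequence, there are subalgebras $B_x\subset\cO_x$, $x\in\Sing\Omega$, such that
\begin{equation}\label{main-A}
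A=\{u\in R\ |\ \text{the germ of $u$ lies in $B_x$ for each }x\in\Sing\Omega\}
\end{equation}
and
\begin{equation}\label{main-ind}
\ind(J,J_k)=\sum_{x\in\Sing\Omega}\dim\cO_x/B_x.
\end{equation}
The local terms are given by
\begin{equation}\label{main-loc}
\dim\cO_x/B_x=p_g(x)-h^{0,1}(Z_{k,x})-\frac12\beta(Z_{k,x})\le p_g(x),
\end{equation}
where $Z_{k,x}$ is a domain in a resolved filling of $(M,J_k)$, bounded by a small deformation of the link of $x$.
\end{mainthm}

Thus no function is lost on account of the global topology of $\Omega$, or at a smooth point, or at a boundary point. The algebras $B_x$ depend on the sequence, but their codimensions are bounded independently of it. This solves the problem above.

\begin{mainthm}\label{thm2}
Let $(M,J)$ be a compact embeddable strictly pseudoconvex CR three-manifold with Stein filling $\Omega$.
\begin{itemize}
\item[(i)] A function $u\in R$ is stable if $u-u(x)\in\fm_x^{\,p_g(x)(p_g(x)+1)}$ for each $x\in\Sing\Omega$.
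\item[(ii)] There is a stable embedding of $(M,J)$ in $\C^4$.
\item[(iii)] If $\Omega$ has at most rational singularities, every embedding is stable. If $\Omega$ is a relatively compact domain in a Stein manifold $V$, every embeddable structure sufficiently close to $J$ is induced by an embedding $M\to V$ close to the inclusion.
\end{itemize}
\end{mainthm}

The proof uses compactness, and it gives no estimate for the size of the neighborhood of $J$.

The sections are arranged as follows. In \S2 we collect known facts on fillings and on the relative index, and show that $A$ has finite codimension. In \S3 we localize the characteristic number and prove Theorem \ref{thm1}. Theorem \ref{thm2} is deduced in \S4. In \S5 we compare the formulas with two classical examples.

\medskip

{\it Notations.} CR manifolds are smooth, compact, connected, strictly pseudoconvex and of dimension three. Subalgebras contain the constants. Homology and cohomology have real coefficients. A statement involving $k$ is asserted for all sufficiently large $k$.

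\section{Fillings and the relative index}

\subsection{Stein fillings}\label{fillings}
An embeddable CR manifold $M$ bounds a relatively compact domain $\Omega$ in a normal Stein surface $V$ which is smooth near $M$; see \cite{HL} and \cite[Theorem 8.1]{L3}. We shrink $V$ so that $V\setminus\Omega\cong M\times[0,1)$ and $\ol\Omega$ is $\cO(V)$-convex. Smooth CR functions extend holomorphically to $\Omega$, smoothly up to $M$. We write $\pi\colon X\to\ol\Omega$ for a resolution of singularities. The exceptional curves have negative definite intersection matrix, and
\begin{equation}\label{h01}
h^{0,1}(X)=\sum_{x\in\Sing\Omega}p_g(x),\qquad p_g(x)=\dim(R^1\pi_*\cO_X)_x.
\end{equation}
The singularity is rational when $p_g(x)=0$.

We shall use three standard facts.
\begin{itemize}
\item[(F1)] A function which is holomorphic on a strictly pseudoconvex Stein domain and smooth up to the boundary is a uniform limit of functions holomorphic near the closure (Henkin, Kerzman, Lieb). By the Oka-Weil theorem, $\cO(V)$ is therefore uniformly dense in $R$.
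\item[(F2)] A connected normal Stein surface has exactly one end. This follows from the Hartogs extension theorem.
\item[(F3)] If $W$ is a Runge open subset, possibly empty, of a normal Stein surface $\Omega$, then $H_j(\Omega,W)=0$ for $j\ge3$; see \cite{AN}.
\end{itemize}
Since the exceptional set has real dimension two, the vanishing in (F3) also holds for the pair of preimages in a resolution. In particular $H_3(X)=0$.

\subsection{The characteristic number}
For a compact oriented 4-manifold $X$ we set $\td(X)=(\chi(X)+\sigma(X))/4$. By Novikov additivity, $\td$ is additive when manifolds are glued along whole boundary components.

\begin{lem}\label{todd}
Suppose that $X$ is connected, that $M=\pa X$ is nonempty and connected, and that $H_3(X)=0$. Then $b^0(X)$ is the rank of $H^2(X)\to H^2(M)$, and
\[
4\td(X)=1-b_1(M)+2\beta(X).
\]
\end{lem}
\begin{proof}
As $H^1(X,M)\cong H_3(X)=0$, we have the exact sequence
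\[
0\to H^1(X)\to H^1(M)\to H^2(X,M)\xrightarrow{\ j\ } H^2(X)\to H^2(M).
\]
The null space of the intersection form is $\ker j$, so $b^0(X)=b_1(M)-b_1(X)$. The source and the target of $j$ have equal dimensions, which gives the first assertion. The second follows from $\chi+\sigma=1-b_1(X)+b^0(X)+2b^+(X)$.
\end{proof}

\subsection{The relative index}
Fix a smooth volume form on $M$. Let $\cF^m$, $m\in\mathbb{Z}$, be the Folland-Stein spaces of the contact distribution. They are Hilbert spaces with $\cF^0=L^2$ and $\bigcap_m\cF^m=C^\infty$. Let $\cH\subset L^2$ be the space of $J$-CR functions and $S$ the orthogonal projection onto $\cH$.

When $J$ is embeddable, $\ol\pa_b$ has closed range \cite{K}. Then $S$ and the partial inverse $G$ of $\ol\pa_b$ are Heisenberg pseudodifferential operators of orders $0$ and $-1$; see \cite{BG}, \cite{E1}. Hence
\begin{equation}\label{SG}
S\colon\cF^m\to\cF^m,\qquad G\colon\cF^{m-1}\to\cF^m
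\end{equation}
are bounded for every $m$, and $G\ol\pa_b=1-S$.

\begin{thm}[\cite{E1}, \cite{EM}, \cite{E2}]\label{epstein}
Let $J$, $J'$ be embeddable CR structures with the same co-oriented contact distribution, bounding strictly pseudoconvex surfaces $X$, $X'$. Then $S'\colon\cH\to\cH'$ is a Fredholm operator whose kernel consists of smooth functions. Its index $\ind(J,J')$ is given by \eqref{index-intro}.
\end{thm}

The first assertion comes from the ellipticity of $S'S+(1-S')(1-S)$ in the Heisenberg calculus. By Lemma \ref{todd}, the formula can be written as
\begin{equation}\label{index-beta}
\ind(J,J')=h^{0,1}(X)-h^{0,1}(X')+\frac12\bigl(\beta(X)-\beta(X')\bigr).
\end{equation}
In particular $\ind(J,J')\le h^{0,1}(X)+\beta(X)/2$. This boundedness is the result of \cite{E3}.

Now let $J_k\to J$ be embeddable structures, with spaces $\cH_k$ and projections $S_k$, and put
\[
N_k=\cH\cap\cH_k^\perp.
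\]
The first assertion of the next proposition, and the perturbation argument in its proof, are from \cite{E1}.

\begin{prop}\label{finite}
We have $\ind(J,J_k)=\dim N_k$. After passing to a subsequence, this number is a constant $d$, and the limit algebra $A$ has codimension at most $d$ in $R$.
\end{prop}
\begin{proof}
The $J_k$-CR equation has the form $\ol\pa_bu+\phi_k\pa_bu=0$, where the deformation tensor $\phi_k$ tends to $0$ in $C^\infty$. By \eqref{SG}, the operator $T_k=G\phi_k\pa_b$ tends to $0$ in norm on each $\cF^m$. Applying $G$ to the equation gives
\begin{equation}\label{Su}
Su=(1+T_k)u,\qquad u\in\cH_k.
\end{equation}
So $S\colon\cH_k\to\cH$ is injective with closed range $A_k$. Its adjoint $S_k\colon\cH\to\cH_k$ is then surjective, with kernel $N_k=\cH\ominus A_k$. This proves the first assertion. The dimensions are bounded by \eqref{index-beta}, so we may assume that they equal $d$.

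For $m\ge0$, the closed subspace $A_k\cap\cF^m$ has codimension at most $d$ in $\cH\cap\cF^m$. Take an $\cF^m$-orthonormal basis of its orthogonal complement. Passing to a diagonal subsequence, we may assume that for each $m$ these bases have constant size and converge weakly. Then the $\cF^m$-distance from $u\in R$ to $A_k\cap\cF^m$ tends to zero exactly when $u$ is $\cF^m$-orthogonal to the weak limits. Such $u$ form a subspace $A^m\subset R$ of codimension at most $d$. These subspaces decrease with $m$, so $\bigcap_mA^m$ also has codimension at most $d$.

Let $u\in\bigcap_m A^m$. Fix $m$ and choose $a_k\in A_k\cap\cF^m$ with $a_k\to u$ in $\cF^m$. By \eqref{Su}, the functions $(1+T_k)^{-1}a_k$ lie in $\cH_k\cap\cF^m$, and they tend to $u$ in $\cF^m$. Smooth functions are dense in $\cH_k\cap\cF^m$, by \eqref{SG} for $J_k$. Letting $m$ grow slowly with $k$, we obtain $u\in A$.
\end{proof}

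We shall use the following remark on conductors twice.

\begin{lem}\label{conductor}
A subalgebra $B$ of codimension at most $p$ in a commutative $\C$-algebra $Q$ contains an ideal of $Q$ of codimension at most $p(p+1)$.
\end{lem}
\begin{proof}
The ideal $\{b\in Q\ |\ bQ\subset B\}$ is the kernel of $B\to\operatorname{End}_\C(Q/B)$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We pass to the subsequence given by Proposition \ref{finite}. Taking further subsequences can only enlarge $A$. Let $\Omega_k$ be the Stein filling of $(M,J_k)$ and $X_k$ a resolution of $\ol\Omega_k$.

\subsection{A map with finitely many degenerate points}
Let $(w_1,\dots,w_n)$ be a proper embedding of $V$ in $\C^n$. By Lemma \ref{conductor}, $A$ contains an ideal of $R$ of finite codimension. Hence there are nonconstant polynomials $q_i$ such that $g_i=q_i(w_i)$ belongs to this ideal. Multiplying by further linear factors, we may assume that the finite set
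\[
P=\{g_1=\dots=g_n=0\}\subset V
\]
is nonempty and contains $\Sing\Omega$. The map
\[
F=(g_i,\ g_iw_j)_{1\le i,j\le n}\colon V\to\C^N
\]
has components in $A$. It is proper, it satisfies $F^{-1}(0)=P$, and it embeds $V\setminus P$. Thus $Y=F(V)$ is a closed analytic surface, homeomorphic to $V/P$. Note that $P$ may contain smooth points of $\Omega$ and points of $M$.

The coherent sheaf $F_*\cO_V/\cO_Y$ is supported at $0$, so for some $c\ge1$ we have
\begin{equation}\label{c}
\bigoplus_{x\in P}\fm_x^c\subset\cO_{Y,0}.
\end{equation}

Choose smooth $J_k$-CR maps $F_k\colon M\to\C^N$ converging to $F$ in $C^\infty$, and extend them holomorphically to $\Omega_k$. We apply the maximum principle to their components, and to $h\circ F_k$ for entire functions $h$ vanishing on $Y$. This gives:
\begin{equation}\label{accumulate}
\text{the sets $F_k(\ol\Omega_k)$ are uniformly bounded and accumulate only on $Y$.}
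\end{equation}

\begin{lem}\label{sheet}
Each point of $F(\Omega\setminus P)$ has a neighborhood $U$ in $\C^N$ such that $F_k$ maps $F_k^{-1}(U)$ biholomorphically onto a graph over $Y\cap U$. These graphs converge to $Y\cap U$ locally in $C^\infty$.
\end{lem}
\begin{proof}
Around $y\in Y\setminus\{0\}$, take small coordinate neighborhoods $U=D\times D'\subset\C^2\times\C^{N-2}$, with $D$, $D'$ balls and $Y\cap U=D\times\{0\}$. Let $\zeta\colon U\to D$ be the projection. By \eqref{accumulate}, the map
\[
\zeta\circ F_k\colon F_k^{-1}(U)\to D
\]
is proper.

Suppose first that $y\notin F(M)$, and take $\ol U$ disjoint from $F(M)$. As $\Omega_k$ is Stein, this is a finite holomorphic map. Its degree $n_k(y)$ is the intersection number of $F_k$ with a small ball transverse to $Y$ at $y$. By homotopy invariance and \eqref{accumulate}, two points in one component of $Y\setminus(F(M)\cup\{0\})$ have the same degree for large $k$. There are two components, the images of $\Omega\setminus P$ and of $V\setminus(\ol\Omega\cup P)$. The second is unbounded, so the degree is zero on it.

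Next let $y\in F(M)\setminus\{0\}$. Since $F_k\to F$ on $M$, the map $\zeta\circ F_k$ embeds $M\cap F_k^{-1}(U)$ as a strictly pseudoconvex hypersurface $\Sigma_k$ dividing $D$ in two. At these boundary points its differential is complex linear of real rank at least three, hence invertible. So it maps a one-sided neighborhood diffeomorphically to the pseudoconvex side of $\Sigma_k$. The fiber over a point of $\Sigma_k$ consists of one boundary point and finitely many interior points. The interior points contribute equally to the degrees on the two sides. Therefore the degree increases by one as we cross to the pseudoconvex side.

It follows that $n_k(y)=1$ for $y\in F(\Omega\setminus P)$. A finite map of degree one onto a ball is biholomorphic, so the image of $F_k$ in $U$ is the graph of a holomorphic map $D\to D'$. This map tends to zero by \eqref{accumulate}, and Cauchy's estimates complete the proof.
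\end{proof}

Fix a small $\e>0$. For $x\in\Sing\Omega$, let $W_x\Subset\Omega$ be the component of $\{|F|<\e\}$ containing $x$. Since $|F|^2$ is real analytic with an isolated zero at $x$, we may assume that $\e^2$ is a regular value, that $W_x\cap P=\{x\}$, and that $\ol W_x$ is a cone over $L_x=\pa W_x$. The link $L_x$ is connected and strictly pseudoconvex. We denote its CR structure by $J_x$.

\begin{lem}\label{cut}
There are domains $W_{k,x}\Subset\Omega_k$ with disjoint closures and smooth strictly pseudoconvex boundaries, and contact diffeomorphisms $\Phi_k\colon L_x\to\pa W_{k,x}$, with the following properties.
\begin{itemize}
\item[(a)] The union $\bigcup_xW_{k,x}$ is Runge in $\Omega_k$.
\item[(b)] We have $|F_k\circ\Phi_k|=\e$ and $F_k\circ\Phi_k\to F$ in $C^\infty(L_x)$. In particular, the induced CR structures $J_{k,x}$ on $L_x$ converge to $J_x$.
\item[(c)] If smooth $J_k$-CR functions $u_k$ converge to $u\in R$ uniformly on $M$, then $u_k\circ\Phi_k\to u$ uniformly on $L_x$.
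\end{itemize}
\end{lem}
\begin{proof}
By Lemma \ref{sheet} and transversality, $\{|F_k|=\e\}$ has a compact smooth component $L_{k,x}$ with diffeomorphisms $\Phi_k\colon L_x\to L_{k,x}$ satisfying (b). By Gray's theorem we may take them to be contact.

Let $W_{k,x}$ be the component of $\Omega_k\cap\{|F_k|<\e\}$ adjacent to $L_{k,x}$. It is a connected normal Stein surface, and $L_{k,x}$ defines an end of it. By (F2) it has no other end. Hence it is relatively compact in $\Omega_k$ with boundary $L_{k,x}$, and different $x$ give different components. A union of components of a sublevel set of a plurisubharmonic function is Runge, which gives (a).

For (c), fix $i$ and $\eta>0$, and let $g_{i,k}$ be the component of $F_k$ which converges to $g_i$. By (F1), there is $v\in\cO(V)$ with $|g_i^c(u-v)|<\eta$ on $\ol\Omega$. By \eqref{c} and Cartan's Theorem B, $g_i^cv=h\circ F$ for an entire function $h$. Then
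\[
|g_{i,k}^cu_k-h\circ F_k|<2\eta
\]
on $M$, and hence on $\ol\Omega_k$. Composing with $\Phi_k$ and using (b), we see that $(g_{i,k}^cu_k)\circ\Phi_k\to g_i^cu$ uniformly on $L_x$. As the $g_i$ have no common zero on $L_x$, (c) follows.
\end{proof}

\subsection{Localization of the characteristic number}
Let $Z_x\subset X$ and $Z_{k,x}\subset X_k$ be the preimages of $\ol W_x$ and $\ol W_{k,x}$. We write $Z$ and $Z_k$ for their unions over $x\in\Sing\Omega$. Since $Z_x$ retracts onto the exceptional curve, $\beta(Z_x)=0$. Applying \eqref{index-beta} and Proposition \ref{finite} to $L_x$, we get
\begin{equation}\label{dx}
0\le\ind(J_x,J_{k,x})=p_g(x)-h^{0,1}(Z_{k,x})-\frac12\beta(Z_{k,x})\le p_g(x).
\end{equation}
We pass to a subsequence along which this local index is a constant $d_x$.

\begin{prop}\label{localization}
We have $d\le\sum_{x\in\Sing\Omega}d_x$.
\end{prop}
\begin{proof}
Remove the interior of $Z_k$ from $X_k$ and glue in $Z$ by $\Phi_k$. The result is a connected oriented 4-manifold $X_k^*$ with boundary $M$. By additivity,
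\[
\td(X_k)-\td(X_k^*)=\td(Z_k)-\td(Z).
\]
Subtracting the local index formulas from the global one, and using $h^{0,1}(X)=h^{0,1}(Z)$, we obtain
\[
d-\sum_xd_x=\bigl(h^{0,1}(Z_k)-h^{0,1}(X_k)\bigr)+\bigl(\td(X)-\td(X_k^*)\bigr).
\]
The first term is nonpositive by \eqref{h01}. By excision, (F3) and Lemma \ref{cut}(a), we have $H_3(X_k^*,Z)\cong H_3(X_k,Z_k)=0$. As $H_3(Z)=0$, it follows that $H_3(X_k^*)=0$. In view of Lemma \ref{todd}, it suffices to prove
\begin{equation}\label{beta-ineq}
b^+(X)\le b^+(X_k^*),\qquad b^0(X)\le b^0(X_k^*).
\end{equation}

We first construct a continuous map $\Psi\colon X_k^*\to\ol\Omega$ equal to the identity on $M$. Since $P$ is finite and $V$ is connected, the identity of $V$ is homotopic to a map which is constant on $P$. Such a map factors through $Y=V/P$. Moreover, $Y$ is a retract of a neighborhood $\mathcal U\subset\C^N$, and $V$ retracts onto $\ol\Omega$. Composing these maps, we get $r\colon\mathcal U\to\ol\Omega$ such that $r\circ F|_{\ol\Omega}$ is homotopic to the identity.

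Now map $X_k^*$ to $\C^N$ by $F_k$ on $X_k\setminus Z_k$ and by $F$ on $Z$, interpolating linearly on collars of the $L_x$. By \eqref{accumulate} and Lemma \ref{cut}(b), the image lies in $\mathcal U$. The restriction to $M$ is homotopic in $\mathcal U$ to $F|_M$. Composing with $r$ and deforming the result on a collar of $M$, we obtain $\Psi$.

Let $a,b\in H^2(\ol\Omega,M)$. Since $H^4(\ol\Omega)=0$, the product $a\cup b$ has a transgression, that is, a class $\Pi\in H^3(M)$ with $\delta\Pi=a\cup b$. Both $\Psi$ and $\pi$ are the identity on $M$, so the two fillings give the same boundary term:
\begin{equation}\label{stokes}
\int_{X_k^*}\Psi^*a\cup\Psi^*b=\int_M\Pi=\int_X\pi^*a\cup\pi^*b.
\end{equation}

Let $\mathcal E$ be the span of the classes of the exceptional curves of $\pi$. The intersection form is negative definite on $\mathcal E$, and a class which vanishes on these curves comes from $\ol\Omega$. Hence
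\[
H^2(X,M)=\pi^*H^2(\ol\Omega,M)\oplus\mathcal E,\qquad H^2(X)=\pi^*H^2(\ol\Omega)\oplus\mathcal E,
\]
and the first sum is orthogonal. So the form \eqref{stokes} has positive index $b^+(X)$, which proves the first inequality of \eqref{beta-ineq}. Since $\mathcal E$ restricts to zero on $M$, the spaces $H^2(X)$ and $H^2(\ol\Omega)$ have the same image in $H^2(M)$. By the existence of $\Psi$, this image is contained in that of $H^2(X_k^*)$. The second inequality now follows from Lemma \ref{todd}.
\end{proof}

\subsection{The local indices}
We next show that the local index $d_x$ imposes $d_x$ independent conditions on the limit algebra. This requires a compactness statement, since an orthonormal basis of the lost functions on $L_x$ might converge weakly to zero. We rule this out by testing against explicit kernels, in the spirit of Kerzman and Stein \cite{KS}, and rescaling to the Heisenberg group.

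\begin{lem}\label{compact}
Let $J_k\to J$ be CR structures on $L$ with a fixed contact distribution. Let $f_k\colon L\to S^{2N-1}\subset\C^N$ be $J_k$-CR maps converging in $C^\infty$ to a $J$-CR embedding $f$. Suppose that $e_k$ is a smooth $J$-CR function of $L^2$ norm one which is orthogonal to all holomorphic polynomials in $f_k$. Then $(e_k)$ has a uniformly convergent subsequence.
\end{lem}
\begin{proof}
Let $\dist$ be a Carnot-Carath\'eodory distance on $L$, and let $[\,\cdot\,]$ be the H\"older seminorm of exponent $1/2$ for this distance. By the Arzel\`a-Ascoli theorem, it suffices to bound $[e_k]$.

If it is unbounded, we pass to a subsequence and renormalize so that $[e_k]=1$ and $\|e_k\|_{L^2}\to0$. Then $e_k\to0$ uniformly. Choose points $p_k\ne p_k'$ with
\[
|e_k(p_k)-e_k(p_k')|\ge\tfrac12r_k^{1/2},\qquad r_k=\dist(p_k,p_k').
\]
Then $r_k\to0$, and we may assume that $p_k\to p$.

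Let $\Hei=\{(z,w)\in\C^2\ |\ \operatorname{Im}w=|z|^2\}$ be the Heisenberg group. We use the coordinates $(z,t)$, where $t=\operatorname{Re}w$, the gauge $\|(z,t)\|=|w|^{1/2}$, and the dilations $\delta_r(z,t)=(rz,r^2t)$. By Darboux's theorem, we identify a neighborhood of $p$ with a neighborhood of $0\in\Hei$ as contact manifolds, in such a way that $J$ is the standard structure at $p$. Put $s_k(y)=p_k\cdot\delta_{r_k}(y)$. Both $s_k^*J$ and $s_k^*J_k$ converge to the standard structure of $\Hei$. Along a subsequence,
\[
r_k^{-1/2}\bigl(e_k\circ s_k-e_k(p_k)\bigr)\to e
\]
locally uniformly. The limit is a continuous CR function on $\Hei$ with $|e(y)|\le C\|y\|^{1/2}$. It is nonconstant by the choice of $p_k'$.

Set $\psi_k(y,q)=1-\langle f_k(y),f_k(q)\rangle$. It is $J_k$-CR in $y$, and
\[
\operatorname{Re}\psi_k(y,q)=\tfrac12|f_k(y)-f_k(q)|^2.
\]
Its differential at $y=q$ is a constant imaginary multiple of the pullback by $f_k$ of the standard contact form of the sphere. This pullback is a contact form for our distribution, because $f_k$ is a CR embedding. Thus Taylor's formula gives, uniformly in $k$ and in $q$ near $p$,
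\begin{equation}\label{taylor}
\psi_k(q\cdot(z,t),q)=\sqrt{-1}\,a_{k,q}\,t+Q_{k,q}(z)+O(\|(z,t)\|^3).
\end{equation}
Here $a_{k,q}$ is real and bounded away from zero, and $Q_{k,q}$ is a complex valued quadratic form in $(z,\ol z)$ whose real part is uniformly positive definite. Since $f$ is an embedding, it follows that $|\psi_k(y,q)|$ is uniformly comparable to $\dist(y,q)^2$ for $y\in L$.

Fix $q\in\Hei$, put $q_k=s_k(q)$, and define
\[
\varphi_k(y)=\bigl(1+r_k^{-2}\psi_k(y,q_k)\bigr)^{-4}.
\]
This is a uniform limit of polynomials in $f_k$, so $\int_Le_k\ol\varphi_k=0$. It satisfies
\begin{equation}\label{decay}
|\varphi_k(y)|\le C\bigl(1+\dist(y,q_k)/r_k\bigr)^{-8},\qquad \int_L\varphi_k=O(r_k^5).
\end{equation}
To see the second estimate, we substitute $y=q_k\cdot\delta_{r_k}(z,t)$ in a fixed small neighborhood of $p$. This produces the factor $r_k^4$. By \eqref{taylor}, the integrand, including the density of the volume form, differs from a constant multiple of
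\[
\bigl(1+\sqrt{-1}\,a_{k,q_k}t+Q_{k,q_k}(z)\bigr)^{-4}
\]
by $O(r_k(1+\|(z,t)\|)^{-7})$. This error is integrable, as $\Hei$ has homogeneous dimension four. The displayed function has zero integral over each $t$-line. The parts of $L$ and of $\Hei$ outside the neighborhood contribute $O(r_k^8)$, and \eqref{decay} follows. Consequently,
\begin{equation}\label{orth}
r_k^{-9/2}\int_L\bigl(e_k-e_k(p_k)\bigr)\ol\varphi_k=O(r_k^{1/2}).
\end{equation}

By \eqref{taylor}, $r_k^{-2}\psi_k(s_k(y),q_k)$ converges to $\psi(q^{-1}y)$ for a polynomial $\psi$ of weighted degree two. The polynomial $\psi$ is CR, so it is a linear combination of $w$ and $z^2$. Its real part is $\frac12|df_p(z)|^2=b|z|^2$ with $b>0$. Hence $\psi=b(|z|^2-\sqrt{-1}\,t)$. Letting $k\to\infty$ in \eqref{orth}, with the majorant from \eqref{decay}, we obtain
\begin{equation}\label{model}
\int_{\Hei}e(y)\,\ol{\bigl(1+\psi(q^{-1}y)\bigr)^{-4}}\,dy=0\qquad\text{for all }q\in\Hei.
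\end{equation}

The Siegel domain $\{\operatorname{Im}w>|z|^2\}$ is filled by the discs $w=\text{const}$. By Lewy's extension argument, $e$ extends holomorphically to this domain, and the maximum principle on the discs gives $|e|\le C|w|^{1/4}$. The Cauchy-Szeg\H{o} kernel of the domain is a constant multiple of
\[
\bigl(\sqrt{-1}(\ol{w'}-w)-2z\ol{z'}\bigr)^{-2};
\]
see \cite[Chapter XII]{St}. Apply the reproducing formula to the Hardy class function $(1-\sqrt{-1}\,\eta w)^{-2}e$, differentiate twice in $w$, and let $\eta\downarrow0$. We find that the integral in \eqref{model} is a nonzero multiple of $\pa_w^2e$ at the point $q+(0,\sqrt{-1}/b)$.

So $\pa_w^2e$ vanishes on a real hypersurface, and hence identically. By the growth bound, $e$ is independent of $w$. It is then an entire function of $z$ which is $O(|z|^{1/2})$ at infinity, so it is constant. This is a contradiction.
\end{proof}

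We can now finish the proof of Theorem \ref{thm1}. Let $\cH(L_x)$ be the space of $L^2$ CR functions of $J_x$. Let $N_{k,x}\subset\cH(L_x)$ be the subspace orthogonal to the $J_{k,x}$-CR functions. By Theorem \ref{epstein} and Proposition \ref{finite}, it consists of smooth functions and has dimension $d_x$. Apply Lemma \ref{compact} with $f_k=\e^{-1}F_k\circ\Phi_k$. After passing to a subsequence, orthonormal bases of $N_{k,x}$ converge uniformly to an orthonormal system
\[
e_{x,1},\dots,e_{x,d_x}\in\cH(L_x).
\]
Define linear functionals on $R$ by
\[
\ell_{x,j}(u)=\int_{L_x}u\,\ol{e_{x,j}}.
\]
They vanish on $A$ by Lemma \ref{cut}(c). They are linearly independent, because $\cO(V)$ is dense in $\bigoplus_x\cH(L_x)$ by (F1) and the Oka-Weil theorem. With Propositions \ref{finite} and \ref{localization}, this gives
\[
\sum_xd_x\le\dim R/A\le d\le\sum_xd_x.
\]
Thus equality holds throughout, and $A$ is the common kernel of the $\ell_{x,j}$.

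It remains to see that $\ell_{x,j}(u)$ depends only on a finite jet of $u$ at $x$. By Lemma \ref{cut}(b), $e_{x,j}$ is orthogonal to all polynomials in $F$. Let $u\in R$ have its germ in $\fm_x^c$. Consider the function equal to $u$ near $\ol W_x$ and to zero near the other components of $\{|F|\le\e\}$. By \eqref{c} and Theorem B, it has the form $h\circ F$ with $h$ holomorphic near the closed ball of radius $\e$. So $u|_{L_x}$ is a uniform limit of polynomials in $F$, and $\ell_{x,j}(u)=0$.

The map $R\to\prod_x\cO_x/\fm_x^c$ is a surjective homomorphism, so each $\ell_{x,j}$ defines a functional on $\cO_x/\fm_x^c$. Let $B_x\subset\cO_x$ be the common kernel of $\ell_{x,1},\dots,\ell_{x,d_x}$. It has codimension $d_x$, and \eqref{main-A} holds. The image of the algebra $A$ in $\cO_x/\fm_x^c$ is $B_x/\fm_x^c$, so $B_x$ is a subalgebra. Finally, \eqref{main-ind} is the equality $d=\sum_xd_x$, and \eqref{main-loc} is \eqref{dx}. This completes the proof of Theorem \ref{thm1}.

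\section{Proof of Theorem \ref{thm2}}

\subsection{Stable functions}
Put $c_x=p_g(x)(p_g(x)+1)$, and let $u$ be as in (i). Suppose that $u$ is not stable. Then there are embeddable structures $J_k\to J$ and a $C^\infty$ neighborhood of $u$ which contains no $J_k$-CR function for any $k$. Pass to the subsequence given by Theorem \ref{thm1}.

By \eqref{main-loc} and Lemma \ref{conductor}, $B_x$ contains an ideal of $\cO_x$ of codimension at most $c_x$. Such an ideal contains $\fm_x^{c_x}$, by Nakayama's lemma. As $B_x$ also contains the constants, the germ of $u$ lies in $B_x$ for each $x$. Hence $u\in A$ by \eqref{main-A}, which is a contradiction. This proves (i).

\subsection{Stable embeddings}
By Cartan's Theorem A, there are $h_1,\dots,h_l\in\cO(V)$ which lie in $\fm_x^{c_x}$ for each $x\in\Sing\Omega$ and have no common zero on $M$. The map $(h_i,\ h_iw_j)_{i,j}$ embeds $M$, and its components are stable by (i).

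For a 3-manifold in $\C^m$, the complex lines spanned by secants and tangents form a subset of real dimension at most six in $\C\mathrm{P}^{m-1}$. So a generic linear projection to $\C^{m-1}$ preserves embeddedness as long as $m\ge5$. Linear combinations of stable functions are stable, and (ii) follows.

If all the singularities are rational, then $c_x=0$ and the condition in (i) is empty. This gives the first assertion of (iii). For the second, embed the Stein manifold $V$ properly in some $\C^m$. By the Docquier-Grauert theorem, $V$ is a holomorphic retract of a neighborhood. The inclusion $M\to\C^m$ is stable, so every nearby embeddable structure $J'$ has a CR map close to it. Composing this map with the retraction gives a $J'$-CR embedding $M\to V$ close to the inclusion. This completes the proof of Theorem \ref{thm2}.

\section{Examples}

\subsection{Circle bundles}
The following example, of the kind found in \cite{CL}, shows that the condition in Theorem \ref{thm2}(i) cannot be dropped.

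Let $C$ be a nonhyperelliptic curve of genus $g\ge3$. Let $\Lambda_k\not\cong K_C$ be line bundles of degree $2g-2$ converging to $K_C$, with hermitian metrics of a fixed positive curvature. The unit circle bundles in the dual bundles give embeddable CR structures $J_k\to J$. The Stein filling of $J$ has one singular point $x$, and the disc bundles are resolved fillings with $\beta=0$.

The disc bundle of $\Lambda^{-1}$ has $h^{0,1}=\sum_{m\ge0}h^1(C,\Lambda^m)$. This equals $g+1$ for $\Lambda=K_C$ and $g$ for $\Lambda=\Lambda_k$. Thus $\ind(J,J_k)=1$, and $B_x$ has codimension one.

This can be seen directly. The CR functions of weight $m$ for the circle action are the sections of $\Lambda^m$. Their dimension drops only for $m=1$, from $g$ to $g-1$. So $B_x$ is cut out by one linear condition on $H^0(C,K_C)$, and the embedding $M\to\C^g$ given by the holomorphic 1-forms is unstable.

\subsection{Smoothings}
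Let $\Omega$ be a Milnor neighborhood of a normal surface singularity $x$, and let $\Omega_k$ be Milnor fibers of a smoothing of $x$. The ambient coordinates belong to the limit algebra, so $B_x=\cO_x$. The domain $Z_{k,x}$ is a Milnor fiber, so $h^{0,1}(Z_{k,x})=0$. Formula \eqref{main-loc} therefore reads
\[
2p_g(x)=b^0(Z_{k,x})+b^+(Z_{k,x}),
\]
which is the formula of Durfee \cite{D} and Steenbrink \cite{Sb}. For a general embeddable deformation with smooth filling, \eqref{main-loc} says that the left-hand side exceeds the right-hand side by exactly twice the number of functions lost at $x$.

\end{document}
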